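\documentclass[a4paper,twoside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CX}{\mathcal X}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Ranks of abelian varieties and omitted finite groups]{Ranks of abelian varieties over fields whose Galois group omits a finite group}
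\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field that is not algebraic over a finite field, and suppose that some finite group is not a Galois group over any finite extension of $K$. We prove that every non-zero abelian variety over $K$ has infinite rank. This settles Larsen's conjecture for all prosolvable Galois groups, in every dimension and every characteristic. The proof combines Hilbert irreducibility with the monodromy of hyperplane sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ranks of abelian varieties and absolute Galois groups}
Let $K$ be a field with absolute Galois group $G_K$, and let $A$ be an abelian variety over $K$. The \emph{rank} of $A$ is the dimension of $A(K)\otimes\BQ$. It is zero if $K$ is \emph{locally finite}, that is, algebraic over a finite field.

\begin{definition}
The field $K$ has the \emph{infinite rank property} if every non-zero abelian variety over $K$ has infinite rank.
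\end{definition}

Frey and Jarden \cite{FreyJarden} proved that a non-zero abelian variety over an infinite finitely generated field $k$ acquires infinite rank over the fixed field of Haar-almost every tuple $(\sigma_1,\dots,\sigma_r)\in G_k^r$. Larsen \cite{Larsen} asked whether there are any exceptional tuples at all. \emph{Larsen's conjecture} predicts that $K$ has the infinite rank property whenever $K$ is not locally finite and $G_K$ is topologically finitely generated. By work of Fehm and Petersen \cite{FP1,FP2}, it would follow from the conjecture of Junker and Koenigsmann \cite{JK} that such a field is \emph{ample}, meaning that every curve with a smooth rational point has infinitely many rational points.

Progress has been of two kinds. One may restrict the abelian variety: Im and Larsen \cite{ILHJ} used the Hales--Jewett theorem to treat, for instance, elliptic curves with rational $2$-torsion in characteristic different from $2$, and T.~and V.~Dokchitser \cite{DD} gave a conditional treatment of elliptic curves over $\BQ$. Or one may allow all abelian varieties and restrict the group. Here the main result is the theorem of Im and Larsen \cite{IL}, which proves the conjecture when $G_K$ is procyclic and the characteristic is not $2$. Pro-$p$ groups are also covered, because they force the field to be ample \cite{CT,Jarden}. This article is of the second kind.

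\subsection{Statement of the main result}
We say that a profinite group $G$ \emph{involves} a finite group $H$ if $H$ is a continuous quotient of an open subgroup of $G$. Otherwise $G$ \emph{omits} $H$. For example, a procyclic group omits $(\BZ/2)^2$, and a prosolvable group omits $A_5$.

\begin{theorem}\label{thm:main}
Let $K$ be a field that is not locally finite. Assume that $G_K$ omits some finite group. Then $K$ has the infinite rank property, and $A(K)$ is Zariski dense in $A$ for every abelian variety $A$ over $K$.
\end{theorem}

We obtain this from a more precise statement. A single abelian variety of finite rank solves the inverse Galois problem over extensions of every large degree.

\begin{theorem}\label{thm:structure}
Let $K$ be a field that is not locally finite. Assume that some non-zero abelian variety over $K$ has finite rank. Then for every finite group $H$ there is an integer $n_0$ such that, for every $n\geq n_0$, there exist a separable extension $L/K$ of degree $n$ and a Galois extension $L'/L$ with group $H$.
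\end{theorem}

\begin{remarks}
\hfill
\begin{enumerate}
\item Theorem \ref{thm:main} contains the rank theorem of \cite{IL}, removes its restriction on the characteristic, and contains the pro-$p$ case. To our knowledge it is new for prosolvable groups with two generators.
\item Finite generation of $G_K$ is not assumed. Thus Theorem \ref{thm:main} also applies to fields about which the conjectures of Larsen and of Junker--Koenigsmann make no prediction.
\item We do not prove Larsen's conjecture in full. Theorem \ref{thm:main} reduces it to groups that involve every finite group. The free profinite groups of rank at least two are of this kind, and our method does not reach them (see \S\ref{se:free}).
\end{enumerate}
\end{remarks}

\subsection{Notation and conventions}
For an abelian group $M$ we write $M_\BQ:=M\otimes\BQ$. If $K^s$ is a separable closure of $K$, then taking traces shows that the $G_K$-invariants of $A(K^s)_\BQ$ are $A(K)_\BQ$.

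A morphism from an integral $k$-variety $Y$ to an abelian variety $A$ is \emph{constant} if its image is finite. If $Y$ is geometrically integral, this is the usual notion. The constant morphisms form a subgroup of $A(Y):=\operatorname{Mor}_k(Y,A)$, and a morphism is constant as soon as a non-zero multiple of it is.

An action of a finite group on a variety is \emph{free} if all geometric points have trivial stabilizer. For a finite set $\Omega$, we denote by $\BQ^\Omega_0\subseteq\BQ^\Omega$ the space of vectors with coordinate sum zero.

We use two classical theorems in the following forms.

\smallskip
\noindent\emph{Hilbert's irreducibility theorem} \cite[Chapter 13]{FJ}. Let $k$ be an infinite finitely generated field, let $U$ be a dense open subset of an affine space over $k$, and let $Y\to U$ be finite \'etale with $Y$ connected. Then the points $\lambda\in U(k)$ with connected fibre $Y_\lambda$ are Zariski dense.

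\smallskip
\noindent\emph{Bertini's theorem} \cite[Corollaire 6.11]{Jouanolou}. Let $k$ be an infinite field, let $Z$ be a geometrically irreducible $k$-variety of dimension $e$, and let $\phi:Z\to\BP^s$ be quasi-finite. Let $\Lambda$ be a general linear subspace of codimension $c\leq e$. Then $\phi^{-1}(\Lambda)$ has dimension $e-c$, and it is geometrically irreducible if $c<e$. It is smooth if $Z$ is smooth and $\phi$ is unramified.

\subsection{Strategy of the proof}
Suppose that $A$ has finite rank over $K$. Then $A(K)_\BQ=A(k)_\BQ$ for a finitely generated subfield $k$. We construct a finite $k$-scheme which cannot become disconnected over any extension of $k$ without raising the rank.

\medskip
\noindent\textbf{Step 1: Producing independent points using monodromy.}
We build an $H$-cover of curves $X\to W$ and a map $f:X\to A$ whose translates under $H$ are linearly independent. Embed $W$ in projective space with degree $n$. A generic hyperplane section of $W$ has $n|H|$ preimages in $X$. We show that the only linear combinations of their images in $A$ that can be constant are the multiples of their sum (Proposition \ref{prop:monodromy}).

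\medskip
\noindent\textbf{Step 2: Producing new rational points using specialization.}
Hilbert's irreducibility theorem gives a hyperplane over $k$ for which enough of this independence survives (Proposition \ref{prop:specialization}). If $G_K$ had more than one orbit on the $n|H|$ points, a combination of the orbit sums would give an element of $A(K)_\BQ$ outside $A(k)_\BQ$. Hence $G_K$ acts transitively, and this provides the fields $L$ and $L'$.

\begin{remark}
Producing points by Hilbert irreducibility goes back to \cite{FreyJarden}. The use of curves in quotients of powers of $A$ by finite groups, together with vectors fixed by the Galois group, comes from the work of Larsen \cite{Larsen} and Im--Larsen \cite{IL,ILHJ}. The two-point incidence variety in \S\ref{se:monodromy} is the one from the uniform position principle \cite[Chapter III, \S1]{ACGH}. The point of our argument is that the quotient curve $W$ need not be rational, or even have many rational points. Its hyperplane sections are enough, and so $H$ can be arbitrary.
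\end{remark}

\subsection{Organization of the paper}
Section \ref{se:criterion} states a criterion for rank growth, Theorem \ref{thm:criterion}, and derives Theorems \ref{thm:main} and \ref{thm:structure} from it. The covers to which the criterion applies are constructed in \S\ref{se:covers}. The two steps above are carried out in \S\ref{se:monodromy} and \S\ref{se:specialization}. Section \ref{se:examples} lists classes of Galois groups covered by our results.

\section{A criterion for rank growth along disconnected fibres}\label{se:criterion}

Let $k$ be an infinite finitely generated field, let $A$ be a non-zero abelian variety over $k$, and let $H$ be a finite group.

\begin{definition}
An \emph{independent $H$-cover} consists of a smooth geometrically connected curve $X$ over $k$, not necessarily proper, with a free action of $H$, and a morphism $f:X\to A$ such that
\[
\sum_{h\in H}c_h\,(f\circ h)\quad\text{is non-constant for every non-zero }(c_h)\in\BZ^H.
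\]
We write $\pi:X\to W:=X/H$ for the quotient map, which is an \'etale $H$-torsor.
\end{definition}

\begin{proposition}\label{prop:covers}
There exists an independent $H$-cover with $W(k)\neq\varnothing$.
\end{proposition}

This is proved in \S\ref{se:covers}. Given a locally closed embedding $W\subseteq\BP^N$ and a linear form $\lambda$, we put
\[
W_\lambda:=W\cap\{\lambda=0\},\qquad X_\lambda:=\pi^{-1}(W_\lambda).
\]

\begin{theorem}\label{thm:criterion}
Let $(X,f)$ be an independent $H$-cover. Let $W\subseteq\BP^N$ be a locally closed embedding whose closure has degree $n\geq2$. Then there is a linear form $\lambda$ over $k$ with the following properties.
\begin{enumerate}
\item The scheme $W_\lambda$ is finite \'etale of degree $n$ over $k$.
\item If $K/k$ is any field extension over which $X_\lambda$ is disconnected, then $A(K)_\BQ\neq A(k)_\BQ$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:structure}}
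Let $A\neq0$ have finite rank over $K$. Choose a finitely generated subfield $k\subseteq K$ over which $A$ is defined, together with finitely many points spanning $A(K)_\BQ$. Since $K$ is not locally finite, we may take $k$ infinite. Then $A(k)_\BQ=A(K)_\BQ$.

Let $(X,f)$ be given by Proposition \ref{prop:covers}, and let $w_0\in W(k)$. On the regular projective model of $W$, the divisor $w_0$ has degree one and is ample. So there is $n_0\geq2$ such that $nw_0$ is very ample for all $n\geq n_0$. Each such $n$ gives an embedding of $W$ whose closure has degree $n$.

Let $\lambda$ be as in Theorem \ref{thm:criterion}. By (ii), the finite \'etale $K$-scheme $X_\lambda\otimes_kK$ is connected, so it is the spectrum of a field $L'$. Its quotient $W_\lambda\otimes_kK$ is then the spectrum of a separable extension $L/K$ of degree $n$. As $\pi$ is an $H$-torsor, $L'/L$ is Galois with group $H$. \qed

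\subsection{Proof of Theorem \ref{thm:main}}
Let $H$ be omitted by $G_K$. The conclusion of Theorem \ref{thm:structure} fails for this $H$, so $K$ has the infinite rank property.

Let $A$ be an abelian variety over $K$, and let $B$ be the Zariski closure of $A(K)$. It is a smooth closed subgroup of $A$. If $B\neq A$, then Poincar\'e's reducibility theorem gives a non-zero abelian subvariety $B'\subseteq A$ with $B\cap B'$ finite. Since $B'(K)\subseteq B$, the group $B'(K)$ is finite. This contradicts the infinite rank property. \qed

\subsection{Roadmap of proof of Theorem \ref{thm:criterion}}\label{se:roadmap}
Let $T$ be the affine space of linear forms on $\BP^N$. By Bertini's theorem, there is a dense open subset $U\subseteq T$ whose members cut the closure of $W$ transversally in $n$ geometric points, all lying in $W$. Consequently
\[
\CX:=\{(x,\lambda)\in X\times U:\lambda(\pi(x))=0\}\longrightarrow U
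\]
is finite \'etale of degree $n|H|$. The variety $\CX$ is integral, being a non-empty open subset of a vector bundle over $X$.

Let $Y\to U$ be the Galois closure of $\CX\to U$, and let $\Gamma$ be its Galois group. Thus $Y$ is integral, but we do not claim that it is geometrically integral. The set
\[
\Omega:=\operatorname{Mor}_U(Y,\CX)
\]
has $n|H|$ elements, and $\Gamma$ acts transitively on it. For $\omega\in\Omega$, let $x_\omega:Y\to X$ be the composite of $\omega$ with the projection to $X$. For $c\in\BZ^\Omega$, put
\[
F_c:=\sum_{\omega\in\Omega}c_\omega\,(f\circ x_\omega)\in A(Y).
\]
The map $c\mapsto F_c$ is a homomorphism of $\Gamma$-modules.

\begin{proposition}\label{prop:monodromy}
If $F_c$ is constant, then all coordinates of $c$ are equal.
\end{proposition}

This is proved in \S\ref{se:monodromy}. Now fix a decomposition
\begin{equation}\label{eq:decomposition}
\BQ_0^\Omega=V_1\oplus\dots\oplus V_s
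\end{equation}
into irreducible $\BQ[\Gamma]$-modules. Suppose that $\lambda\in U(k)$ has connected fibre $Y_\lambda=\Spec k'$, and let $y\in Y(k')$ be the corresponding point. Then $k'/k$ is Galois with group $\Gamma$. The map $\omega\mapsto x_\omega(y)$ is a $\Gamma$-equivariant bijection $\Omega\to X_\lambda(k')$, and $c\mapsto F_c(y)$ induces a $\Gamma$-equivariant linear map
\[
\operatorname{sp}_\lambda:\BQ^\Omega\longrightarrow A(k')_\BQ.
\]

\begin{proposition}\label{prop:specialization}
There exists $\lambda\in U(k)$ such that $Y_\lambda$ is connected and $\operatorname{sp}_\lambda$ is injective on each $V_i$.
\end{proposition}

This is deduced from Proposition \ref{prop:monodromy} in \S\ref{se:specialization}.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Take $\lambda$ as in Proposition \ref{prop:specialization}. Assertion (i) holds because $\lambda\in U(k)$.

Let $K/k$ be an extension over which $X_\lambda$ is disconnected. Choose a $k$-embedding of $k'$ into $K^s$, and let $\Gamma'\subseteq\Gamma$ be the image of $G_K$. Then $\Gamma'$ has at least two orbits on $\Omega$, so it fixes a non-zero vector of $\BQ^\Omega_0$. Projecting along \eqref{eq:decomposition}, we find an index $i$ and a non-zero vector $v\in V_i$ fixed by $\Gamma'$. The element $P:=\operatorname{sp}_\lambda(v)$ is fixed by $G_K$, so $P\in A(K)_\BQ$.

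Suppose that $P\in A(k)_\BQ$. Then $P$ is fixed by $\Gamma$. Since $\operatorname{sp}_\lambda$ is equivariant and injective on $V_i$, the vector $v$ is fixed by $\Gamma$ as well. But $\Gamma$ is transitive on $\Omega$, so it fixes no non-zero vector of $\BQ_0^\Omega$. This contradiction proves (ii).
\end{proof}

\section{Independent covers via Bertini's theorem}\label{se:covers}

In this section we prove Proposition \ref{prop:covers}. Let $H$ act on
\[
Z:=(A\times\BP^1)^H
\]
by permuting the factors through the regular action. Put $e:=\dim Z\geq2$, and let $q:Z\to Z/H$ be the quotient map. It is finite, and $Z/H$ is projective. Let $Z^\circ\subseteq Z$ be the open subset on which $H$ acts freely. Then $q$ is \'etale on $Z^\circ$, and $q(Z^\circ)$ is smooth.

Since $k$ is infinite, we can choose pairwise distinct points $t_h\in\BP^1(k)$ for $h\in H$. The point $z_0:=(0,t_h)_{h\in H}$ lies in $Z^\circ(k)$. Put $w_0:=q(z_0)$, and fix an embedding $Z/H\subseteq\BP^r$.

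\begin{lemma}\label{le:bertini}
Let $Q_1,\dots,Q_{e-1}$ be general quadrics over $k$ through $w_0$. Then
\[
D:=q^{-1}(Q_1\cap\dots\cap Q_{e-1})
\]
is a geometrically irreducible curve, and $D\cap Z^\circ$ is smooth.
\end{lemma}

\begin{proof}
The quadrics through $w_0$ define an immersion of $\BP^r\setminus\{w_0\}$ into a projective space. Its composite with $q$ is quasi-finite on $Z\setminus Hz_0$ and unramified on $Z^\circ\setminus Hz_0$. By Bertini's theorem, $D\setminus Hz_0$ is geometrically irreducible of dimension one, and its intersection with $Z^\circ$ is smooth.

The differentials of the quadrics through $w_0$ span the cotangent space of $Z/H$ at the smooth point $w_0$. Hence $D$ is also smooth of dimension one at the points of $Hz_0$. In particular these points are not isolated in $D$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:covers}]
Let $X:=D\cap Z^\circ$. By Lemma \ref{le:bertini} it is a smooth geometrically connected curve. The group $H$ acts freely on it, and $w_0$ is a $k$-point of $X/H$. Let $p_h:Z\to A$ be the projection indexed by $h\in H$, and let $f:=p_1|_X$. The maps $f\circ h$ are the restrictions of the $p_h$, in some order.

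Let $(c_h)\in\BZ^H$ be non-zero, and put $g:=\sum_h c_hp_h:Z\to A$. We must show that $g$ is non-constant on $X$, and for this we may work over $\overline k$. The map $g$ is surjective and $A\neq0$. So if $\Theta$ is an ample effective divisor on $A$, then $g^*\Theta$ is a non-zero effective divisor on $Z$. The curve $D$ is a complete intersection of $e-1$ divisors in the ample class $M:=q^*\mathcal O(2)$. Therefore
\[
g^*\Theta\cdot D=g^*\Theta\cdot M^{e-1}>0.
\]
Thus $g$ is non-constant on $D$, and hence on its dense open subset $X$.
\end{proof}

\section{Linear independence via monodromy}\label{se:monodromy}

In this section we prove Proposition \ref{prop:monodromy}, with the notation of \S\ref{se:roadmap}. We do not determine $\Gamma$. Its orbits on pairs are all that we need, and these do not depend on the characteristic.

The group $H$ acts freely on $\Omega$ through its action on $\CX$, and this action commutes with that of $\Gamma$. We call the $n$ orbits of $H$ the \emph{blocks}. Note that $x_{h\omega}=h\circ x_\omega$.

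\begin{lemma}\label{le:pairs}
The group $\Gamma$ acts transitively on the pairs $(\omega,\omega')$ whose entries lie in different blocks. For each such pair, the morphism $(x_\omega,x_{\omega'}):Y\to X\times X$ is dominant.
\end{lemma}

\begin{proof}
Consider
\[
\CX^{(2)}:=\{(x,x',\lambda)\in\CX\times_U\CX:\pi(x)\neq\pi(x')\}.
\]
It is the complement in $\CX\times_U\CX$ of the graphs of the elements of $H$. Hence it is finite \'etale over $U$, and the associated $\Gamma$-set is the set of pairs in the statement. It is non-empty because $n\geq2$.

Two distinct points of $\BP^N$ impose independent conditions on linear forms. So $\CX^{(2)}$ is an open subset of a vector bundle over the open set $\{\pi(x)\neq\pi(x')\}$ of $X\times X$. As $X$ is geometrically integral, $\CX^{(2)}$ is integral and dominates $X\times X$. Its connectedness gives the transitivity. It also shows that $(\omega,\omega'):Y\to\CX^{(2)}$ is surjective, which gives the dominance.
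\end{proof}

Let $\Sigma$ be the group of all permutations of $\Omega$ that commute with $H$. It is isomorphic to the wreath product $H\wr S_n$, and it contains the image of $\Gamma$.

\begin{lemma}\label{le:submodules}
Every $\Gamma$-submodule of $\BQ^\Omega$ is stable under $\Sigma$.
\end{lemma}

\begin{proof}
The set $\Omega\times\Omega$ is the disjoint union of the sets $\{(\omega,h\omega):\omega\in\Omega\}$, for $h\in H$, and of the set of pairs in different blocks. Each of these sets is stable under $\Sigma$. Each is a single $\Gamma$-orbit, by the transitivity of $\Gamma$ on $\Omega$ and by Lemma \ref{le:pairs}. So $\Gamma$ and $\Sigma$ have the same orbits on $\Omega\times\Omega$.

A matrix commutes with a permutation group exactly when its entries are constant on the orbits on pairs. It follows that
\[
\End_\Gamma(\BQ^\Omega)=\End_\Sigma(\BQ^\Omega).
\]
By Maschke's theorem, a $\Gamma$-submodule is the image of a $\Gamma$-equivariant projector. This projector commutes with $\Sigma$, so its image is stable under $\Sigma$.
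\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monodromy}]
Let $R\subseteq\BQ^\Omega$ be the span of the vectors $c\in\BZ^\Omega$ for which $F_c$ is constant. Then $F_c$ is constant for every $c\in R\cap\BZ^\Omega$. The space $R$ is a $\Gamma$-submodule, so it is stable under $\Sigma$ by Lemma \ref{le:submodules}.

We first show that a vector $c\in R$ supported on the union of two blocks is zero. We may assume that $c$ is integral. Let the two distinct blocks be $H\omega$ and $H\omega'$, and put
\[
g:=\sum_{h\in H}c_{h\omega}\,(f\circ h),\qquad g':=\sum_{h\in H}c_{h\omega'}\,(f\circ h).
\]
Then $F_c=g\circ x_\omega+g'\circ x_{\omega'}$. By Lemma \ref{le:pairs}, the map $(x,x')\mapsto g(x)+g'(x')$ is constant on $X\times X$. Hence $g$ and $g'$ are constant. Since the cover is independent, $c=0$.

Now let $c\in R$ and $\omega,\omega'\in\Omega$ be arbitrary. There is $\tau\in\Sigma$ which sends $\omega$ to $\omega'$ and fixes every element outside $H\omega\cup H\omega'$. Indeed, put $\tau(h\omega):=h\omega'$, and also $\tau(h\omega'):=h\omega$ if the two blocks are different. The vector $c-\tau c$ lies in $R$ and is supported on at most two blocks, so it vanishes. Therefore $c_\omega=c_{\omega'}$.
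\end{proof}

\section{Specialization via Hilbert irreducibility}\label{se:specialization}

In this section we prove Proposition \ref{prop:specialization}. It is a variant of N\'eron's specialization theorem. Because the modules $V_i$ are irreducible, it suffices to keep finitely many points away from the torsion. The next lemma is well known, and we include a proof that covers positive characteristic.

\begin{lemma}\label{le:torsion}
For every $m\geq1$, only finitely many torsion points of $A(\overline k)$ have degree at most $m$ over $k$.
\end{lemma}

\begin{proof}
Extend $A$ to an abelian scheme $\mathcal A$ over a regular integral scheme $S$ of finite type over $\BZ$ with function field $k$. Let $s\in S$ be a closed point, with residue field $\BF_q$ of characteristic $p$. The regular local ring at $s$ is dominated by a valuation ring of $k$ with residue field $\BF_q$. Extend it to a valuation ring $O$ of $\overline k$. The reduction map
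\[
A(\overline k)=\mathcal A(O)\longrightarrow\mathcal A_s(\overline{\BF}_q)
\]
sends the points of degree at most $m$ into the finite group $\mathcal A_s(\BF_{q^{m!}})$. It is injective on torsion of order prime to $p$.

Suppose that $k$ has characteristic zero. The $p$-primary and prime-to-$p$ parts of a torsion point are multiples of it, so their degrees are at most its degree. We have just shown that there are finitely many possible prime-to-$p$ parts. A second closed point, of a different residue characteristic, shows the same for the $p$-primary parts.

Suppose that $k$ has characteristic $p$. Before choosing $s$, shrink $S$ so that all geometric fibres of $\mathcal A[p]\to S$ have the same number of points. As $\mathcal A[p]$ is finite and flat, reduction is surjective on $p$-torsion points, and so it is bijective on them. It is therefore injective on all torsion, and the lemma follows.
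\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:specialization}]
For each $i$, choose a non-zero vector $c_i\in V_i\cap\BZ^\Omega$. Its coordinates have sum zero, so they are not all equal. By Proposition \ref{prop:monodromy}, the morphism $F_{c_i}:Y\to A$ is non-constant.

Let $E\subseteq A$ be the set of closed torsion points of degree at most $|\Gamma|$. It is finite by Lemma \ref{le:torsion}. Hence each $F_{c_i}^{-1}(E)$ is a proper closed subset of $Y$, and its image in $U$ is a proper closed subset. By Hilbert's irreducibility theorem, there is $\lambda\in U(k)$ outside these images such that $Y_\lambda=\Spec k'$ is connected.

Let $y\in Y(k')$ be the corresponding point. The point $F_{c_i}(y)$ has degree at most $[k':k]=|\Gamma|$ and does not lie in $E$, so it has infinite order. Thus the $\Gamma$-equivariant map $\operatorname{sp}_\lambda$ is non-zero on the irreducible module $V_i$. It is therefore injective on $V_i$.
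\end{proof}

\section{Examples}\label{se:examples}

\subsection{Classes of Galois groups}

\begin{corollary}\label{cor:classes}
Let $K$ be a field that is not locally finite. Then $K$ has the infinite rank property in each of the following cases.
\begin{enumerate}
\item $G_K$ has an open prosolvable subgroup.
\item There is an integer $r$ such that every open subgroup of $G_K$ is topologically generated by $r$ elements.
\item $G_K$ satisfies a non-trivial group law.
\item For some prime $p$, a Sylow $p$-subgroup of $G_K$ is topologically finitely generated.
\item For infinitely many $n$, the field $K$ has no separable extension of degree $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), let $N$ be an open normal prosolvable subgroup. Choose $m\geq5$ with $|A_m|>[G_K:N]$. If an open subgroup $G'$ mapped onto $A_m$, then the image of $G'\cap N$ would be normal and solvable, hence trivial. This is impossible by the choice of $m$, so $G_K$ omits $A_m$. In case (ii), $G_K$ omits $(\BZ/2)^{r+1}$. In case (iii), some finite group violates the law because free groups are residually finite, and $G_K$ omits that group. Theorem \ref{thm:main} applies in these three cases.

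In case (iv), let the Sylow subgroup have $r$ generators. An open subgroup of index prime to $p$ contains a Sylow $p$-subgroup of $G_K$, so it does not map onto $(\BZ/p)^{r+1}$. We apply Theorem \ref{thm:structure} to this group, with $n$ prime to $p$. In case (v), we apply it to the trivial group.
\end{proof}

\subsection{Fixed fields of automorphisms of $\overline\BQ$}
Let $\sigma_1,\dots,\sigma_r\in G_\BQ$. Corollary \ref{cor:classes} shows that their fixed field has the infinite rank property whenever their restrictions to every finite Galois extension of $\BQ$ generate a solvable group.

Case (i) of the corollary is compatible with any prescribed behaviour at a finite level. Let $F/\BQ$ be finite Galois, let $s_1,\dots,s_r\in\Gal(F/\BQ)$, and let $S$ be the group they generate. By compactness, there is a minimal closed subgroup $G\subseteq G_\BQ$ with image $S$. By minimality, any lifts $\sigma_i\in G$ of the $s_i$ generate $G$ topologically, and the kernel of $G\to S$ lies in the Frattini subgroup of $G$. This kernel is thus pronilpotent. Hence the tuples covered by Corollary \ref{cor:classes}(i) are dense in $G_\BQ^r$.

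\subsection{Free profinite groups}\label{se:free}
A free profinite group of rank $r\geq2$ has open subgroups of every index $n$, and they are free of rank $n(r-1)+1$. Such a group satisfies the conclusion of Theorem \ref{thm:structure}, so that theorem gives no information on ranks in this case. Almost every tuple in $G_\BQ^r$ generates a free profinite group of rank $r$ \cite[\S18.5]{FJ}. For $r\geq2$, the tuples to which Theorem \ref{thm:main} applies therefore form a set of measure zero, about which the almost-everywhere theorem of \cite{FreyJarden} says nothing.

\begin{thebibliography}{ACGH85}

\bibitem[ACGH85]{ACGH}
E.~Arbarello, M.~Cornalba, P.~A.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[CT00]{CT}
J.-L.~Colliot-Th\'el\`ene, \emph{Rational connectedness and Galois covers of the projective line}, Ann. of Math. (2) \textbf{151} (2000), 359--373.

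\bibitem[DD09]{DD}
T.~Dokchitser and V.~Dokchitser, \emph{A note on Larsen's conjecture and ranks of elliptic curves}, Bull. Lond. Math. Soc. \textbf{41} (2009), 1002--1008.

\bibitem[FP10]{FP1}
A.~Fehm and S.~Petersen, \emph{On the rank of abelian varieties over ample fields}, Int. J. Number Theory \textbf{6} (2010), 579--586.

\bibitem[FP21]{FP2}
A.~Fehm and S.~Petersen, \emph{Ranks of abelian varieties and the full Mordell--Lang conjecture in dimension one}, in Abelian varieties and number theory, Contemp. Math. \textbf{767}, Amer. Math. Soc., 2021.

\bibitem[FJ74]{FreyJarden}
G.~Frey and M.~Jarden, \emph{Approximation theory and the rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc. (3) \textbf{28} (1974), 112--128.

\bibitem[FJ08]{FJ}
M.~D.~Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[IL08]{IL}
B.-H.~Im and M.~Larsen, \emph{Abelian varieties over cyclic fields}, Amer. J. Math. \textbf{130} (2008), 1195--1210.

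\bibitem[IL13]{ILHJ}
B.-H.~Im and M.~Larsen, \emph{Some applications of the Hales--Jewett theorem to field arithmetic}, Israel J. Math. \textbf{198} (2013), 35--47.

\bibitem[Jar03]{Jarden}
M.~Jarden, \emph{On ample fields}, Arch. Math. \textbf{80} (2003), 475--477.

\bibitem[Jou83]{Jouanolou}
J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in Mathematics \textbf{42}, Birkh\"auser, 1983.

\bibitem[JK10]{JK}
M.~Junker and J.~Koenigsmann, \emph{Schlanke K\"orper (slim fields)}, J. Symbolic Logic \textbf{75} (2010), 481--500.

\bibitem[Lar03]{Larsen}
M.~Larsen, \emph{Rank of elliptic curves over almost separably closed fields}, Bull. London Math. Soc. \textbf{35} (2003), 817--820.

\end{thebibliography}

\end{document}
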